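\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{M}}
\newcommand{\bG}{\mathbf G}
\newcommand{\cE}{\mathcal E}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Zp}{\mathbb Z_p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fk}{\mathfrak k}

\title{Pro-$p$ identities and arboreal representations of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

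\begin{abstract}
Abért and Virág conjectured that linear groups over commutative pro-$p$ rings have only zero-dimensional embeddings into the group of $p$-adic automorphisms. We prove this for closed images, over every residually finite commutative ring and for every bounded rooted tree. Fariña-Asategui stated the result over arbitrary integral domains. We do not reach that generality. We show that his proof relies on a false statement, and that his theorem would settle the open problem of whether free pro-$p$ groups are linear as abstract groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a \emph{bounded} rooted tree: each vertex at level $k$ has $m_k$ children, where $2\le m_k\le M$. The level stabilizers $\St(k)$ define a metric on $\Aut T$. By \cite[Theorem 2.4]{BS}, the Hausdorff dimension of a closed subgroup $G$ is the lower limit of
$$\frac{\log|G:\St_G(k)|}{\log|\Aut T:\St(k)|}.$$
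If this sequence tends to $0$, then $G$ has \emph{strong zero Hausdorff dimension}. For the $p$-adic tree, $W_p$ denotes a Sylow pro-$p$ subgroup of $\Aut T$.

\begin{Conjecture}[{Abért and Virág \cite[Conjecture 8.4]{AV}}]\label{conj}
If $R$ is a commutative pro-$p$ ring, every embedding of a subgroup of $\GL_n(R)$ into $W_p$ has zero-dimensional image.
\end{Conjecture}

We take images to be closed, as does the proof in \cite{FA}. One cannot pass to closures instead, because $W_p$ has dense free subgroups \cite[Theorem 10]{AV}.

Fariña-Asategui \cite[Theorem 1]{FA} stated that linear groups over any integral domain have strong zero Hausdorff dimension on any bounded tree. His argument rests on \cite[Theorem 2.1]{FA}, which asserts that almost all projections of a level-transitive, positive-dimensional closed group to subtrees are weakly branch. That assertion is false.

\begin{Proposition}\label{example}
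The free pro-$p$ group of countably infinite rank is isomorphic to a closed level-transitive subgroup of $W_p$ of positive Hausdorff dimension. None of the projections of this subgroup is weakly branch.
\end{Proposition}

Hence \cite[Theorem 1]{FA} would imply that no non-abelian free pro-$p$ group is linear, as an abstract group, over any field. To our knowledge this is open; see the last section of \cite{JZ}. \textbf{We neither prove nor refute the statement for arbitrary integral domains, so our result falls short of \cite[Theorem 1]{FA}.} We prove it for the following rings, which may have zero-divisors.

\begin{Theorem}\label{main}
Let $R$ be a commutative ring whose ideals of finite index intersect trivially, and let $T$ be a bounded tree. Every closed subgroup of $\Aut T$ that is abstractly isomorphic to a subgroup of $\GL_n(R)$ has strong zero Hausdorff dimension.
\end{Theorem}

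This covers all commutative profinite rings, and so proves Conjecture \ref{conj}. Neither level-transitivity nor continuity of the embedding is assumed.

The proof has two independent steps. A \emph{pro-$p$ identity} of a pro-$p$ group is a non-trivial element of a free pro-$p$ group of finite rank all of whose values in the group are trivial.

\begin{Theorem}\label{tree}
Let $T$ be bounded and $G\le\Aut T$ closed. If, for every $p$, a Sylow pro-$p$ subgroup of $G$ satisfies a pro-$p$ identity, then $G$ has strong zero Hausdorff dimension.
\end{Theorem}

\begin{Theorem}\label{identity}
For every $n$ and $p$ there is a pro-$p$ identity in two variables that holds in all $p$-subgroups of $\GL_n(R)$, for all finite commutative rings $R$.
\end{Theorem}

The proof of Theorem \ref{tree} takes about a page and uses no branch groups. It extends the orbit counting of Abért and Virág for solvable groups \cite[Theorems 5 and 6]{AV}, with fixed vectors replaced by kernels of Fox derivatives. It also recovers the corollary on laws in \cite{FA}, since laws are pro-$p$ identities and pass to closures.

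\begin{Corollary}
If a subgroup of $\Aut T$ satisfies a law, its closure has strong zero Hausdorff dimension.
\end{Corollary}

Theorem \ref{identity} takes more work, and makes the whole proof longer than the argument in \cite{FA}. This work cannot be bypassed. By Proposition \ref{example}, Conjecture \ref{conj} contains the conjecture that non-abelian free pro-$p$ groups are not linear over pro-$p$ rings \cite{LS}. That conjecture was known for $n=2$ and $p$ odd (Zubkov \cite{Zub}), for $n=p=2$ in characteristic $2$ (Ben-Ezra and Zelmanov \cite{BZ}), and over local fields (Barnea and Larsen \cite{BL}). Zelmanov announced it for $p$ large with respect to $n$; see \cite{BZ}. We know of no earlier proof in general.

We borrow generic matrices and successive correction from Zubkov, and the use of Noetherianity to control leading terms from Zelmanov and \cite{BZ}. The absorption of traces by Capelli polynomials is due to Razmyslov; see \cite{Row}. The use of adjoint trace rings and non-standard isogenies follows Pink \cite{Pink}.

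\subsection*{Organization} Section \ref{s2} proves Theorem \ref{tree} and Proposition \ref{example}. Section \ref{s3} proves Theorem \ref{identity} and then Theorem \ref{main}.

\subsection*{Notation} We write $\mathcal L_k$ for the $k$th level of $T$ and $N_k=|\mathcal L_k|$. Generation of profinite groups is topological. We use the following facts about a free pro-$p$ group \cite{RZ}: closed subgroups are free, and non-trivial elements have procyclic centralizers. If the group is non-abelian, then non-trivial closed normal subgroups are non-abelian, and any two of them have non-trivial commutator.

\section{Identities and positive-dimensional subgroups}\label{s2}

\subsection{Chains of subgroups}

The completed group algebra over $\Fp$ of the free pro-$p$ group on $x_1,\dots,x_r$ is $\Fp\langle\langle X_1,\dots,X_r\rangle\rangle$, where $X_i=x_i-1$. The \emph{degree} of $w\ne1$ is the order of the power series $w-1$.

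\begin{lemma}\label{chain}
Let $P$ be a pro-$p$ group with an identity $w$ of degree $d$. Let $P=U_0>U_1>\cdots$ be open subgroups with $|U_j:U_{j+1}|=p$, and let $C_j$ be the normal core of $U_j$. Then
$$\sum_j p^{-j}\log_p|C_j:C_{j+1}|\le 2d.$$
\end{lemma}

\begin{proof}
Write power series as $\nu=\nu(0)+\sum_i(\partial_i\nu)X_i$. Put $\nu_d=w-1$, and successively choose $\nu_{e-1}$ of order $e-1$ among the $\partial_i\nu_e$. Then $\nu_0$ is a unit.

Let $A_j$ be the module of functions $U_j\backslash P\to\Fp$, with $(gf)(o)=f(og)$. Every non-zero submodule of $A_j$ has a non-zero fixed vector, and so contains the constant $1$. Let $Z_{e,j}\subseteq A_j$ be the common kernel of all $\nu_e(g_1,\dots,g_r)$ with $g_i\in P$. It is a submodule, $Z_{0,j}=0$ and $Z_{d,j}=A_j$. Put $z_{e,j}=p^{-j}\dim Z_{e,j}$.

As $U_{j+1}$ is normal in $U_j$, we can identify $U_{j+1}\backslash P$ with $(U_j\backslash P)\times\Fp$ so that
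$$(o,t)g=(og,t+c_g(o)),\qquad c_g\in A_j.$$
Then $A_{j+1}$ consists of the polynomials in $t$ of degree less than $p$ over $A_j$. The degree filtration has $p$ factors isomorphic to $A_j$, so $z_{e,j+1}\le z_{e,j}$. Also, $h\mapsto c_h$ identifies $C_j/C_{j+1}$ with a submodule $C$ of $A_j$.

Suppose $C\neq0$, and let $e\ge1$ be least with $C\subseteq Z_{e,j}$. We claim that $Z_{e,j+1}\subseteq A_j$. Suppose not. Since $1\in C$, some $h\in C_j$ acts by $t\mapsto t+1$. Applying $h-1$ repeatedly gives an element of $Z_{e,j+1}$ of degree one. The coefficients of $t$ in the elements of degree at most one form a submodule, so $Z_{e,j+1}$ contains some $f=t+f_0$ with $f_0\in A_j$.

For $g\in P$ and $h\in C_j$ we have
$$(g-1)f\in A_j,\qquad (gh-1)f=(g-1)f+gc_h,$$
and $C_j$ acts trivially on $A_j$. Replace $g_i$ by $g_ih$ in the equation $\nu_e(g_1,\dots,g_r)f=0$ and subtract. This gives $(\partial_i\nu_e)(g_1,\dots,g_r)\,g_ic_h=0$. Hence $C\subseteq Z_{e-1,j}$, against the choice of $e$.

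The claim gives $z_{e,j+1}=z_{e,j}/p$, and so
$$p^{-j}\dim C\le z_{e,j}\le2(z_{e,j}-z_{e,j+1}).$$
Sum over $j$. For each $e\in\{1,\dots,d\}$, the differences on the right add up to at most~$1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tree}]
Let $P$ be a Sylow pro-$p$ subgroup of $G$, with an identity of degree $d$. Let $K_v$ be the kernel of its action on the orbit $v^P$. If $v$ has parent $u$, put
$$\gamma(v)=\frac{\log_p|K_u:K_v|}{|v^P|}.$$
Refine the chain of vertex stabilizers along a ray into steps of index $p$. By Lemma \ref{chain}, the sum of $\gamma$ along the ray is at most $2d$.

The group $\St_P(k-1)/\St_P(k)$ embeds in the product of the groups $K_u/K_v$, one for each orbit on $\mathcal L_k$. So the logarithm to base $p$ of its order is at most $\sum_{v\in\mathcal L_k}\gamma(v)$. Averaging over rays gives
$$\sum_{k\ge1}N_k^{-1}\log_p|\St_P(k-1):\St_P(k)|\le2d.$$
Now $|G:\St_G(k)|$ is the product of the indices $|P:\St_P(k)|$ over the primes $p\le M$. Therefore $\log|G:\St_G(k)|=\sum_{i\le k}a_iN_i$ with $a_i\to0$. This is $o(N_k)$, because $N_i\le2^{i-k}N_k$. On the other hand, $\log|\Aut T:\St(k)|\ge N_k(\log2)/M$.
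\end{proof}

\subsection{A positive-dimensional free group}

\begin{proof}[Proof of Proposition \ref{example}]
Let $F$ be the free pro-$p$ group in question. Fix a descending chain of open normal subgroups $\Phi_j$ with trivial intersection. We construct $F=U_0>U_1>\cdots$ with successive indices $p$.

For even $k$, let $Q$ be the permutation group induced on $U_k\backslash F$. The map $F\to Q$ kills almost all basis elements, so it lifts to a surjection onto the permutational wreath product $C_p\wr Q$. Let $U_{k+1}$ be the stabilizer in $F$ of a point above the trivial coset.

For odd $k$, take the least $j$ with $U_k\not\le\Phi_j$. Let $U_{k+1}$ be a maximal open subgroup of $U_k$ containing $U_k\cap\Phi_j$. This step decreases $|U_k\Phi_j:\Phi_j|$, so $\bigcap_kU_k=1$.

Thus $F$ acts faithfully and level-transitively on the $p$-adic tree of cosets, and its image is conjugate into $W_p$. The even steps give $\log_p|F:\St_F(k)|\ge p^{k-2}$ for all $k\ge1$, so the dimension is positive. Each $U_k$ acts faithfully on the subtree below the vertex $U_k$, so every projection is a free pro-$p$ group. Such a group has no two non-trivial commuting closed subgroups with trivial intersection, and is therefore not weakly branch.
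\end{proof}

The faulty step in \cite{FA} is inequality (2.4). It is deduced from the injectivity of a projection, but injectivity need not pass to the congruence quotients.

\section{Identities of linear groups}\label{s3}

\subsection{Linear groups over a pro-$p$ domain}

Until Subsection \ref{last}, $R$ denotes a normal complete Noetherian local domain with finite residue field of characteristic $p$. It has maximal ideal $\fm$ and fraction field $K$, with algebraic closure $\Omega$. By Nagata's theorem, the normalization of a complete Noetherian local domain in a finite extension of its fraction field is finite over it. We may therefore enlarge $K$ finitely, and do so without comment.

A \emph{model} is a finitely generated pro-$p$ group $G\le\GL_n(K)$ such that:
\begin{itemize}
\item for some $0\ne d\in R$, the map $g\mapsto dg$ is continuous into $\Mat_n(R)$;
\item there is a continuous surjection $\psi$ from $G$ onto a non-abelian free pro-$p$ group.
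\end{itemize}

\begin{theorem}\label{nomodel}
There is no model.
\end{theorem}

Suppose that models exist. Write $N=\ker\psi$, and $\bG$ for the Zariski closure of $G$. Open subgroups of $G$ are models. So is $\sigma(G)$, for a rational representation $\sigma$ of $\bG$ with $G\cap\ker\sigma\le N$. For finitely many closed normal subgroups $H_i$ of $G$, the facts on free groups give
\begin{equation}\label{prime}
H_i\not\le N\text{ for all }i\quad\Longrightarrow\quad\psi\Big(\bigcap_iH_i\Big)\text{ is not solvable.}
\end{equation}

Let $D$ be the least value of $\dim\bG$ over all models and all rings $R$. If $\bG$ is connected of dimension $D$, it is almost simple. Indeed, its map to the product of its adjoint simple quotients has solvable kernel, so by \eqref{prime} the image of $G$ in one of them is a model.

A model stabilizes a finitely generated $R$-lattice. Its characteristic polynomials thus have coefficients in $R$, and they reduce to $(t-1)^n$ modulo $\fm$ because $G$ is pro-$p$. Call the model \emph{tight} if $p$ and the coefficients of
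$$\det(t-g)-(t-1)^n\qquad(g\in G)$$
generate an $\fm$-primary ideal. By the topological Nakayama lemma, $R$ is then finite over the closed subring generated by finitely many of these coefficients.

Equivalently, a model is tight if $\fm$ is the only prime containing $p$ modulo which all eigenvalues are roots of unity. So tightness is unchanged on enlarging $K$ or passing to an open subgroup. For connected almost simple $\bG$, it is also the same in all non-trivial representations, since the weights of each span a subgroup of finite index in the character lattice.

\begin{lemma}
There is a tight model with $\dim\bG=D$.
\end{lemma}

\begin{proof}
Take a model with $\bG$ connected of dimension $D$, and pass to a non-trivial absolutely irreducible representation. Let $g_1,\dots,g_r$ generate $G$. Shirshov's theorem \cite{Row} gives finitely many monomials in the $g_i$ with the following property: $B=S[g_1,\dots,g_r]$ is a finite $S$-module for every subring $S\subseteq R$ over which these monomials are integral.

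Let $S$ be the closed subring generated by the coefficients of their characteristic polynomials. It is a quotient of a power series ring over $\Zp$ in finitely many variables. Then $B$ is compact, so it contains $G$. Since $B$ spans $\Mat_n(K)$, the finite-dimensional algebra $\Frac(S)B$ is prime, hence simple. It splits over a finite extension $K'$ of $\Frac(S)$, so a conjugate of $B$ lies in $\Mat_n(K')$. This makes $G$ a tight model over the normalization of $S$ in $K'$.
\end{proof}

Fix a tight model with $\dim\bG=D$ and with $\dim R$ least. We may assume that $\bG\le\mathrm{SL}_n$ is a split adjoint simple group defined over the prime field. We may also assume that $N\ne1$: pass to an open subgroup whose free quotient has rank at least three, and kill a basis element of that quotient.

\begin{lemma}\label{deep}
For every $0\ne c\in R$, some $g\in G\setminus N$ satisfies $g-1\in c\,\Mat_n(R)$. The same holds in any rational representation of $\bG$ over $K$.
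\end{lemma}

\begin{proof}
For a height-one prime $\fp$, choose a $G$-stable lattice over the discrete valuation ring $R_\fp$. Let $H_\fp$ be the kernel of the action on its reduction. If $H_\fp\le N$, the reduction is a tight model over the normalization of $R/\fp$. Its Zariski closure lies in the special fibre of the flat closure of $\bG$, so has dimension at most $D$. This contradicts minimality. Hence $H_\fp\not\le N$.

Let $H$ be the intersection of the $H_\fp$ over the finitely many $\fp$ containing $cd$. By \eqref{prime}, every term of the lower central series of $H$ contains an element $g\notin N$. Elements of the $m$th term act trivially modulo $\fp^m$ on each of these lattices. So for large $m$, the matrix $c^{-1}(g-1)$ is integral at every height-one prime. It lies in $\Mat_n(R)$ by normality.

For the last assertion, note that the entries of $\sigma(g)-1$ are fixed polynomials, without constant term, in the entries of $g-1$.
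\end{proof}

\subsection{Scalar operators}

Put $\cE=\Zp[[G]]$. Let $V$ be a non-trivial absolutely irreducible representation of $\bG$ over $K$, with characteristic polynomial $\chi$. Let $\Lambda$ be the image of $\cE$ in $\End V$. Let $S^0\subseteq R$ be the closed subring generated by the coefficients of $\chi(x)^{\dim V}$ for $x\in\Lambda$. By tightness, $S^0$ is Noetherian and $R$ is finite over it. Its normalization is $S_V=R\cap\Frac(S^0)$. As above, the algebra $\Frac(S_V)\Lambda$ is simple.

\begin{lemma}\label{absorb}
Every non-zero ideal $J$ of $\Lambda$ contains $zS_V$ for some $0\ne z\in S_V$.
\end{lemma}

\begin{proof}
Put $m=(\dim V)^2$. The Capelli polynomial
$$\sum_{\rho\in\mathrm{Sym}(m)}\operatorname{sgn}(\rho)\,y_0x_{\rho(1)}y_1\cdots x_{\rho(m)}y_m$$
does not vanish on $\End V$, which $\Lambda$ spans. So the closed additive span $J_0$ of its values on $\Lambda$ is a non-zero ideal.

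Replacing every $x_i$ by $(t-x)x_i$ multiplies the polynomial by the determinant of left multiplication by $t-x$, which is $\chi(x)^{\dim V}$. Comparing coefficients of $t$ shows that $S^0J_0\subseteq J_0$. Thus $J_0J\subseteq J$ is a non-zero $S^0$-stable ideal. It spans the simple algebra $\Frac(S^0)\Lambda$, so it contains $z_0S^0$ for some $0\neq z_0\in S^0$. Finally, a non-zero multiple of $S_V$ lies in $S^0$.
\end{proof}

We apply this to the Lie algebra, using the following standard facts \cite[\S1]{Pink}. Put $\bG_1=\bG$ and $n_1=n$. Call $\bG$ \emph{special} if it has type $B_l$, $C_l$ ($l\ge2$) or $F_4$ and $K$ has characteristic $2$, or type $G_2$ and $K$ has characteristic $3$.

\begin{itemize}
\item If $\bG$ is not special, put $I=\{1\}$. Then $U_1=\operatorname{Lie}\bG$ has exactly one non-trivial composition factor $V_1$.
\item If $\bG$ is special, put $I=\{1,2\}$. There are an adjoint group $\bG_2\le\mathrm{SL}_{n_2}$ of dual type and isogenies $\iota_1:\bG_1\to\bG_2$ and $\iota_2:\bG_2\to\bG_1$, defined over $\Fp$, whose composites are the Frobenius maps. Each $U_i=\ker d\iota_i$ has exactly one non-trivial composition factor $V_i$. As $\bG$-modules, $V_1$ and $V_2$ have the short and the long roots, respectively, as their non-zero weights. In types $B_2$, $F_4$ and $G_2$ we can take $\bG_2=\bG_1$ and $\iota_1=\iota_2=\iota$.
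\end{itemize}

The $V_i$ are absolutely irreducible and defined over the prime field. Write $\sigma_i,\chi_i,\Lambda_i,S_i$ for the representation and the objects attached to $V_i$. Below, $\Frac$ denotes the total ring of fractions.

\begin{lemma}\label{scalars}
There are a Noetherian subring $S\subseteq R^I$, with $R^I$ finite over $S$ and $S=R^I\cap\Frac(S)$, and a non-zero-divisor $z\in S$, with the following properties.
\begin{enumerate}
\item For each $(s_i)\in zS$, some element of $\cE$ acts as $s_i$ on $V_i$ for all $i\in I$.
\item For each $0\ne b\in R$, there is $c=(c_i)\in S$ with $0\ne c_i\in b\fm$. In the special case, $c$ can be chosen so that, for every $r$,
$$c_1^{k+r}\mid c_2^k\quad\text{and}\quad c_2^{k+r}\mid c_1^{pk}\qquad\text{for all large }k.$$
\end{enumerate}
\end{lemma}

\begin{proof}
If $\bG$ is not special, take $S=S_1$ and apply Lemma \ref{absorb}. Assume now that $\bG$ is special.

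\emph{Field automorphisms.} Suppose that $\tau\in\Aut\Omega$ satisfies $\tau\chi_i(g)=\chi_j(g)$ for all $g\in G$, where $i\le j$. The irreducible representations $g\mapsto\sigma_i(\tau g)$ and $\sigma_j$ of $G$ are then conjugate. By density, the same matrix conjugates $\sigma_j(\bG)$ to $\sigma_i(\bG)$.

If $i\ne j$, there are therefore as many short roots as long ones. The type is then $B_2$, $F_4$ or $G_2$, and $\sigma_2=\sigma_1\iota$. So in either case the matrix normalizes $\sigma_i(\bG)$, whose algebraic automorphisms are inner. Since $\sigma_i$ is injective on $\bG(\Omega)$, there is $y\in\bG(\Omega)$ such that, for all $g\in G$,
\begin{equation}\label{rigid}
\tau g=ygy^{-1}\quad\text{if }i=j,\qquad\qquad\tau g=y\,\iota(g)\,y^{-1}\quad\text{if }i\ne j.
\end{equation}

In particular, an automorphism fixing $S_1$ or $S_2$ pointwise fixes every $\chi_1(g)$ and $\chi_2(g)$. So each coefficient of these polynomials has a $p^m$th power in $S_1\cap S_2$. By tightness, choose finitely many coefficients $s$ of polynomials $\chi_1(g)$ such that $R$ is finite over the closed ring they generate. Let $S_0$ be the closed ring generated by their $q$th powers, where $q$ is a large power of $p$. Then $S_0\subseteq S_1\cap S_2$, and $R$ is finite over $S_0$.

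\emph{The ring $S$.} Let $\fk_i$ be the kernel of $\cE\to\Lambda_i$, and put $Q_i=\Frac(S_i)\Lambda_i$.

Suppose first that $\fk_i\subsetneq\fk_j$. The image $J$ of $\fk_j$ in $\Lambda_i$ contains a non-zero multiple of $S_i\Lambda_i$, by Lemma \ref{absorb}. So some non-zero $u\in S_i$ multiplies the finite $S_i$-module $Q_i\cap\Mat_{\dim V_i}(R)$ into $J$. Lemma \ref{deep} gives $g\ne1$ with $\sigma_i(g)-1\in u\,\Mat_{\dim V_i}(R)$, hence in $J$. Then $\sigma_j(g)=1$, which is impossible.

If the kernels are incomparable, apply Lemma \ref{absorb} to the image of each in the other quotient. This proves (1) with $S=S_1\times S_2$.

If the kernels are equal, then $\Lambda_1\cong\Lambda_2$ as topological rings. By Lemma \ref{absorb}, $Q_i$ is obtained from $\Lambda_i$ by inverting non-zero central elements, so the isomorphism extends to $Q_1\cong Q_2$. Extend the induced isomorphism of centres to $\tau\in\Aut\Omega$. Reduced characteristic polynomials correspond, so $\tau\chi_1=\chi_2$ on $\cE$. Also $\tau$ is continuous on $S_1$, because a non-zero multiple of $S_1$ lies in $\Lambda_1$. Hence $\tau S_1=S_2$, and (1) holds with
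$$S=\{(x,\tau x):x\in S_1\}.$$
In this case each $\tau s$ is a coefficient of some $\chi_2(g)$, so $\tau S_0\subseteq S_1$ for large $q$. By \eqref{rigid}, $\tau^2g$ is conjugate to $\iota^2(g)$, the Frobenius image of $g$. Therefore $\tau^2x=x^p$ on $S_0$.

\emph{The element $c$.} Choose $0\ne e\in S_0\cap b\fm$. Put $f=e$ if the kernels are incomparable, and $f=\tau e$ if they are equal. In both cases
$$c=(e^3f^2,\;e^{2p}f^3)\in S.$$
Both $c_2/c_1$ and $c_1^p/c_2$ are divisible by $ef$, and each $c_i$ divides a power of $ef$. This proves (2).
\end{proof}

\subsection{Lifting approximate centralizers}

\begin{proof}[Proof of Theorem \ref{nomodel}]
Embed $G$ in $E=\prod_{i\in I}\Mat_{n_i}(K)$, using $\iota_1$ for the second factor. The ring $\cE$ acts on $E$ through conjugation. It preserves $U=\prod_iU_i$ and the order $B=\prod_i\End_R(L_i)$, where the $L_i$ are $G$-stable lattices.

The normal subgroup $N\neq1$ is Zariski dense in $\bG$. Elements whose centralizer is a maximal torus form a dense open set \cite{St}, so we can choose such an element $a\in N$. Put $\theta=a-1\in\cE$, so that $\theta x=axa^{-1}-x$. This operator is semisimple on $E$. Let $\pi$ be the projection onto its image along its kernel, and put
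$$A=\pi B\oplus(1-\pi)B\supseteq B.$$
For $c$ as in Lemma \ref{scalars}, put
$$G_k=G\cap(1+c^kB),\qquad H_k=G\cap(1+c^kA).$$

\emph{Step 1: the choice of $c$.} If $b$ is divisible enough, the following hold.
\begin{enumerate}
\item[(a)] $cA\subseteq B$ and $c\theta^{-1}\pi A\subseteq A$. In particular, $G_k\subseteq H_k\subseteq G_{k-1}$.
\item[(b)] Each of the operators $c\theta^{-1}\pi$ and $cs\pi$ ($s\in S$) agrees on $U$ with an element of the ideal $\cE\theta\cE$.
\item[(c)] For large $k$, every $g\in H_k$ satisfies $g-1\in U+c^{k+2}B$.
\end{enumerate}

For (a), clear denominators.

For (b), take submodules $U_i''\subset U_i'\subseteq U_i$ with $U_i'/U_i''=V_i$. The other composition factors are trivial and $a$ is semisimple, so $\theta U_i\subseteq U_i'$ and $\theta U_i''=0$. Hence, if $\lambda\in\cE$ induces $s\in zS$ as in Lemma \ref{scalars}(1), then $\theta\lambda\theta=s\theta^2$ on $U$. Now $\theta^{-1}\pi$ is $\theta^2$ times a polynomial in $\theta$ over $\Frac(S)$. Clearing its denominators gives (b).

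For (c), write $g-1=(X_i)_{i\in I}$. A linear form vanishing on $\operatorname{Lie}\bG_i$ is the linear part at $1$ of an equation of $\bG_i$. Its value at $X_i$ is thus given by a polynomial in $X_i$ with all terms of degree at least two. This proves (c) if $\bG$ is not special, once $b$ clears the fixed denominators involved.

If $\bG$ is special, $U_i$ is cut out by these forms together with the linear parts of $\iota_i$. Up to terms of degree at least two in $X_i$, the latter take as values the entries of $X_2$ when $i=1$, and the $p$th powers of the entries of $X_1$ when $i=2$. So (c) follows from the divisibilities in Lemma \ref{scalars}(2).

\emph{Step 2: realizing the operators.} Let $\Theta$ be one of the operators in (b), and let $k$ be large. We claim that for each $g\in H_k$ there is $g'\in N$ with
\begin{equation}\label{realize}
g'-1\equiv\Theta(g-1)\pmod{c^{k+2}A}.
\end{equation}
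The map $g\mapsto g-1$ embeds $G_{k-1}/G_{2k-2}$ in $c^{k-1}B/c^{2k-2}B$ as a closed $\cE$-submodule. The image of $N\cap G_{k-1}$ is also a submodule. It contains $\theta(g-1)$ for all $g\in G_{k-1}$, since $a\in N$. So if $\mu\in\cE\theta\cE$ agrees with $\Theta$ on $U$, then $\mu(g-1)\equiv g'-1$ modulo $c^{2k-2}B$ for some $g'\in N$. As $\mu-\Theta$ kills $U$ and maps $B$ into $A$, the claim follows from (c).

\emph{Step 3: leading terms stabilize.} For large $k$, the set $H_k$ is a group and
$$H_k\to A/cA,\qquad g\mapsto c^{-k}\pi(g-1)$$
is a homomorphism. Let $\Gamma_k$ be its image. By \eqref{realize} with $\Theta=cs\pi$, we have
$$\Gamma_k\subseteq S\Gamma_k\subseteq\Gamma_{k+1}.$$
Since $A/cA$ is a Noetherian $S$-module, $\Gamma_k=\Gamma_{k+1}$ for all large $k$.

\emph{Step 4: successive correction.} Let $m$ be large, and suppose that $g\in G_2$ and $w=g^{-1}aga^{-1}\in H_m$. All congruences in this step are modulo $c^{m+1}A$. We have
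$$\theta g=g(w-1)\equiv w-1,$$
so $w-1\equiv\pi(w-1)$. Because $\Gamma_m=\Gamma_{m-1}$, there is $u\in H_{m-1}$ with $c\pi(u-1)\equiv-(w-1)$. Apply \eqref{realize} to $u$ with $\Theta=c\theta^{-1}\pi$. It gives $x\in N\cap H_{m-1}$ with $\theta(x-1)\equiv-(w-1)$. Replacing $g$ by $gx$ replaces $w$ by $w'=x^{-1}w\,axa^{-1}$, and
$$w'-1\equiv(w-1)+\theta(x-1)\equiv0.$$
Thus $w'\in H_{m+1}$, and still $gx\in G_2$.

Start with any $g\in G_k$, for a fixed large $k$, and iterate. The corrections tend to~$1$, because $c_i\in\fm$. Their product converges to some $x\in N$ such that $gx$ commutes with $a$. Hence $G_k\subseteq C_G(a)N$. The normal subgroup $\psi(G_k)$ is therefore abelian, and so trivial. This contradicts Lemma \ref{deep}.
\end{proof}

\subsection{Proof of the main results}\label{last}

\begin{proof}[Proof of Theorem \ref{identity}]
Let $F$ be free pro-$p$ of rank two. Send its basis to the generic matrices $1+(x_{ij})$ and $1+(y_{ij})$ in $\GL_n(\Zp[[x_{ij},y_{ij}]])$. By Theorem \ref{nomodel}, the kernel contains some $w_0\ne1$. By specialization, $w_0$ vanishes on $1+\Mat_n(\fm)$ for every finite commutative local ring $(R,\fm)$ of residue characteristic $p$.

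By Zassenhaus's theorem, solvable linear groups of degree $n$ over fields have derived length at most some $l=l(n)$. Choose non-commuting elements $u,v$ in the $l$th derived subgroup of $F$. They freely generate a free pro-$p$ group, so $w=w_0(u,v)\ne1$.

Let $P\le\GL_n(R)$ be a $p$-group, with $R$ finite and commutative. Decomposing $R$, we may assume that it is local. The values of $u$ and $v$ on $P$ lie in $1+\Mat_n(\fm)$. They are trivial unless the residue characteristic is $p$. In both cases $w$ vanishes on $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G\le\Aut T$ be closed, with an abstract embedding into $\GL_n(R)$. Let $P$ be a Sylow pro-$p$ subgroup of $G$, and let $w$ be the identity of Theorem \ref{identity}. Take $x,y\in P$ and an ideal $J$ of finite index in $R$.

By Serre's theorem, subgroups of finite index in a finitely generated pro-$p$ group are open \cite{RZ}. So the map $\overline{\langle x,y\rangle}\to\GL_n(R/J)$ is continuous, and its image is a $p$-group. It therefore kills $w(x,y)$. The ideals $J$ intersect trivially, so $w(x,y)=1$. Theorem \ref{tree} now applies.
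\end{proof}

\end{document}
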